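\documentclass[11pt,a4paper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,thmtools,thm-restate,tcolorbox,xspace}
\usepackage{hyperref,cleveref}
\declaretheorem[numberwithin=section]{theorem}
\declaretheorem[sibling=theorem]{lemma}
\newcommand{\CONGEST}{\textsf{CONGEST}\xspace}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\clip}{clip}
\DeclareMathOperator{\polylog}{polylog}

\title{Distributed Sparsest Cut via Flow Superposition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that a network can approximate its own conductance $\phi$ as well as the best known polynomial-time algorithm, in a number of rounds that is optimal up to logarithmic factors. Our main result is a \CONGEST algorithm for unweighted graphs that finds a cut of conductance $O(\phi\sqrt{\log n})$ in $O(\log^5 n/\phi)$ rounds. Earlier algorithms return an estimate $O(\sqrt\phi)$ in $O(\log^2 n/\phi)$ rounds [Maus \textcircled{r} de Vos; 2025], or an estimate $O(\phi\log^2 n)$ in $\polylog(n)/\phi^4$ rounds [Chen, Meierhans, Probst Gutenberg, Saranurak; SODA~25].

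The main tool is a random walk that follows a signed sum of $O(\log n)$ single-commodity flows and updates the signs as it moves. It replaces the chaining argument behind earlier $O(\sqrt{\log n})$-approximations, and its state fits in one message.

For arbitrary polynomially bounded weights, we find a cut of conductance $O(\phi\log n)$ in $\polylog(n)/\phi$ rounds. We also compute the estimate of Maus \textcircled{r} de Vos with high probability in the optimal $O(\log n/\phi)$ rounds.
\end{abstract}

\tableofcontents
\newpage

\section{Introduction}
The sparsest cut of a graph is its worst bottleneck: the vertex set whose boundary is smallest in proportion to its total degree. This ratio, the conductance, governs how quickly random walks mix~\cite{SJ89}. Finding sparse cuts is also the basic step in distributed expander decompositions~\cite{CS19,CMGS25}. A sequential algorithm can approximate the conductance within a factor $O(\sqrt{\log n})$~\cite{ARV09}. The fastest distributed algorithms lose a square root instead, and the more accurate ones are slower by a polynomial factor. We show that speed and accuracy can be had together.

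We work in the \CONGEST model. The input is a connected undirected graph $G=(V,E)$ with $n$ vertices and hop diameter $D$, which is also the communication network. Vertices have unique identifiers and initially know their incident edges. In each synchronous round, $O(\log n)$ bits may cross each edge in each direction. Edge weights $w_e$ are integers between $1$ and $W\le n^{O(1)}$, and the graph is unweighted if $W=1$.

Let $d_x$ be the weighted degree of $x$. For $\emptyset\ne S\subsetneq V$, let $\Vol(S):=\sum_{x\in S}d_x$ and let $\partial S$ be the set of edges leaving $S$. The \emph{conductance} of $S$ is
\[
\phi(S):=\frac{w(\partial S)}{\nu(S)},\qquad\text{where }\nu(S):=\min\{\Vol(S),\Vol(V\setminus S)\}.
\]
The conductance of $G$, or its \emph{sparsest cut value}, is $\phi:=\min_S\phi(S)$. Cheeger's Inequality (see~\cite{SJ89}) states that $\lambda_2/2\le\phi\le\sqrt{2\lambda_2}$, where $\lambda_2$ is the second smallest eigenvalue of the normalized Laplacian.

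\subsection{Our Contribution on Sparsest Cut Approximation}
An algorithm \emph{finds} a cut $S$ if every vertex learns $\phi(S)$ and whether it belongs to $S$. Our main theorem is the following.

\begin{restatable}{theorem}{ThmMain}\label{thm:main}
There is a randomized \CONGEST algorithm that, on an unweighted graph of conductance $\phi$, runs for $O(\log^5 n/\phi)$ rounds and w.h.p.\ finds a cut $S$ with
\[
\phi\le\phi(S)\le O(\sqrt{\log n})\cdot\phi .
\]
On a weighted graph, the same guarantee takes $O(W\log^5 n/\phi)$ rounds.
\end{restatable}

There are two results to compare with. Maus \textcircled{r} de Vos~\cite{MdV25} estimate $\lambda_2$ by the power method. In $O(\log^2 n/\phi)$ rounds they obtain a value $\tilde\phi$, but no cut, with\footnote{Their theorem states the upper bound as $\sqrt{2.01\phi}$. Its proof uses $\lambda_2\le\phi$ at a point where Cheeger's Inequality gives $\lambda_2\le2\phi$. On the hypercube we have $\lambda_2=2\phi$, and their algorithm outputs at least $2\sqrt\phi$. We therefore compare with \eqref{eq:mdv}, which is what the proof gives. The bound $\sqrt{2.01\phi}$ does follow from \Cref{thm:main} when $\phi\log n$ is below a small constant. We do not claim it for larger $\phi$.}
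\begin{equation}\label{eq:mdv}
\phi\le\tilde\phi\le\sqrt{2\lambda_2+0.01\phi}=O(\sqrt\phi).
\end{equation}
The ratio $\tilde\phi/\phi$ can be of order $1/\sqrt\phi$, which can be polynomial in $n$. \Cref{thm:main} brings the ratio down to $O(\sqrt{\log n})$ and returns the cut, at the price of a factor $\log^3n$ in rounds.

Second, as observed in~\cite{MdV25}, the work of Chen, Meierhans, Probst Gutenberg, and Saranurak~\cite{CMGS25} gives the ratio $O(\log^2n)$ on unweighted graphs in $\polylog(n)/\phi^4$ rounds. We improve both the ratio and the exponent of $1/\phi$.

\paragraph{Large Weights.}
The factor $W$ in \Cref{thm:main} arises because a heavy edge has no more bandwidth than a light one. We do not know how to remove it while keeping the ratio $O(\sqrt{\log n})$. It can be removed for the ratio $O(\log n)$.

\begin{restatable}{theorem}{ThmWeighted}\label{thm:weighted}
There is a randomized \CONGEST algorithm that, on a weighted graph of conductance $\phi$, runs for $O(\log^8 n/\phi)$ rounds and w.h.p.\ finds a cut $S$ with $\phi(S)\le O(\log n)\cdot\phi$.
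\end{restatable}

\paragraph{Large Conductance.}
When $\phi$ is close to a constant, the spectral estimate \eqref{eq:mdv} remains the more accurate one. We compute it faster for every $\phi$.

\begin{restatable}{theorem}{ThmSpectral}\label{thm:spectral}
For every constant $\eps>0$, there is a randomized \CONGEST algorithm that, on a weighted graph, runs for $O(D+\log n/\sqrt{\lambda_2})=O(\log n/\phi)$ rounds and w.h.p.\ gives every vertex a value $\tilde\lambda$ with $\lambda_2\le\tilde\lambda\le(1+\eps)\lambda_2$. For $\eps=1/400$, the value $\tilde\phi:=(2\tilde\lambda)^{1/2}$ satisfies \eqref{eq:mdv}.
\end{restatable}

\paragraph{Optimality.}
Even very coarse estimates of $\phi$ need $\Omega(D)$ rounds on graphs with $D=\Theta(\log n/\phi)$~\cite{MdV25}. So the exponent of $1/\phi$ in all three theorems is optimal, and \Cref{thm:spectral} closes the logarithmic gap left in~\cite{MdV25}. None of the algorithms needs to know $\phi$.

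\subsection{Our Contributions on Flows}
\Cref{thm:main} rests on two statements about flows. A \emph{flow} assigns numbers $f_{xy}=-f_{yx}$ to the two orientations of each edge, and sends $w_{xy}f_{xy}$ units from $x$ to $y$. Its net outflow per unit of degree is
\[
(\dv f)_x:=\frac1{d_x}\sum_y w_{xy}f_{xy}.
\]
We call $f$ a \emph{$\psi$-flow} if $|f_{xy}|\le1/\psi$ on all edges and $|(\dv f)_x|\le1$ at all vertices. It \emph{fits} $b\in\R^V$ if $|(\dv f)_x-b_x|\le1/4$ for all $x$. We write $U:=\Vol(V)$, so $n\le U\le n^{O(1)}$.

The first statement computes one flow. The corresponding routine of~\cite{CMGS25} takes $\polylog(n)/\psi^3$ rounds.

\begin{restatable}[Flow or Cut]{theorem}{ThmFlow}\label{thm:flow}
Let $1/(8U)\le\psi\le1$, and let $b\in[-1,1]^V$ satisfy $\sum_xd_xb_x=0$. A deterministic \CONGEST algorithm finds, in $O(D+\log^2n/\psi)$ rounds, either a cut of conductance at most $4\psi$ or a $\psi$-flow that fits $b$.
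\end{restatable}

The second statement is the main new idea. Routing $k$ flows side by side multiplies the congestion by $k$. We show that a factor $\sqrt k$ suffices to mix across almost all of the $k$ underlying cuts, from every starting vertex.

\begin{restatable}[Flow Superposition]{theorem}{ThmWalk}\label{thm:walk}
Let $1/\psi$ be a positive integer, let $f^1,\dots,f^k$ be $\psi$-flows, and put $\beta^i:=\dv f^i$. The sign walk of these flows, defined in \Cref{ssec:overview}, takes at most $2k/\psi$ steps. If $P_{xy}$ is the probability that it ends at $y$ when started at $x$, then:
\begin{enumerate}
\item $\sum_xd_xP_{xy}=d_y$ for every $y$.
\item If $d_x$ walks start at each vertex $x$, the expected number of crossings of an edge $e$ is at most $w_e/(2\sqrt k)$ in each step, and hence at most $\sqrt k\,w_e/\psi$ in total.
\item $\sum_{i=1}^k(P\beta^i)_x^2\le6\ln(U/d_x)$ for every $x$.
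\end{enumerate}
\end{restatable}

The bound in Item 3 does not grow with $k$. If the $\beta^i$ are the sign vectors of $k$ bisections, it says that for all but $O(\log n)$ of them, the walk from $x$ has a constant probability of ending on either side.

\subsection{Related Work}
\paragraph{Distributed Sparse Cuts.}
Algorithms based on ordinary random walks~\cite{DMP15,KM15,CS19} lose at least a square root in the conductance, as does~\cite{MdV25}. The algorithm of~\cite{CMGS25} avoids this loss by computing flows with a parallel push-relabel method.

\paragraph{The Cut-Matching Game.}
Khandekar, Rao, and Vazirani~\cite{KRV09} obtained the ratio $O(\log^2n)$ from polylogarithmically many single-commodity flows. Arora and Kale~\cite{AK16} and Orecchia, Schulman, Vazirani, and Vishnoi~\cite{OSVV08} improved it to $O(\log n)$. Our outer loop is their matrix exponential method, and \Cref{thm:weighted} is a distributed implementation of it on top of \Cref{thm:flow}. Spalding-Jamieson~\cite{Spa26} recently gave a sequential cut player that yields the ratio $O(\log n/\log\log n)$. This matches a barrier of Sherman~\cite{She09} for the game without re-routing of flow. The barrier does not apply here, because we add flows edge by edge before extracting paths.

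\paragraph{The Ratio $O(\sqrt{\log n})$.}
This ratio is due to Arora, Rao, and Vazirani~\cite{ARV09}, as is the idea of certifying it by an expander flow. Sherman~\cite{She09} made their chaining argument algorithmic and obtained the ratio $O(\sqrt{\log n/\eps})$ from $n^\eps\polylog n$ maximum flows. A factor $n^{\Theta(\eps)}$ is also present in the work of Kolmogorov's parallel version~\cite{Kol25}, and in the recent separator algorithms of Kolmogorov and Spalding-Jamieson~\cite{KS26}. In \CONGEST, these flows would all compete for the same edges. Our algorithm uses $O(\log^2n)$ flows for each guess of $\phi$. A recent preprint~\cite{OAI26} reports that the underlying semidefinite relaxation of uniform sparsest cut has integrality gap $(\log n)^{1/2-o(1)}$; we do not use this result.

\paragraph{Origins of the Techniques.}
Speeding up a Markov chain by adding a velocity to its state is known as lifting~\cite{DHN00,CLP99}, and the zig-zag process~\cite{BFR19} also uses velocities in $\{-1,1\}^k$. The last step in the proof of \Cref{thm:walk} is the level-1 inequality, also called Chang's lemma; see~\cite{IMR14}. The fact that conditioning a stationary walk on its start costs only $O(\log n)$ in log-likelihood is used for a different walk in~\cite{Spa26}.

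The iteration in \Cref{thm:flow} is a damped Peaceman--Rachford splitting~\cite{LM79}. Accelerated first-order methods have been applied to flows before~\cite{LRS13,She17}, and our level-cut argument follows the one for push-relabel~\cite{HRW17}. \Cref{thm:spectral} uses the classical Chebyshev acceleration from a random start~\cite{KW92}.

\subsection{Technical Overview}\label{ssec:overview}
\paragraph{Where the Logarithm Is Lost.}
To test a guess $\psi$ for the conductance, we try to route an expander through $G$, one phase at a time. The pairs routed so far define a Euclidean distance on $V$. A phase makes progress by connecting vertices that are far apart in this distance. The standard method projects onto a random line and routes a flow across the median. One projection guarantees only about a $1/\log n$ fraction of the possible progress. A vertex and its partner must be separated in many of $k=\Theta(\log n)$ projections before we can conclude that they are far apart.

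\paragraph{The Sign Walk.}
We compute a flow $f^i$ for each of $k$ projections. For uniformly random signs $z\in\{-1,1\}^k$, the flow $f^z:=\sum_iz_if^i$ has expected absolute value at most $\sqrt k/\psi$ on each edge. This is the source of the factor $\sqrt{\log n}$. Each walker carries its own $z$ and follows $f^z$. Below, $t^+:=\max\{t,0\}$.

\begin{tcolorbox}[title=\textbf{Sign Walk},colback=gray!8,colframe=gray!40,coltitle=black]
\textbf{Input:} $\psi$-flows $f^1,\dots,f^k$ with $\beta^i=\dv f^i$, and a start vertex $x$.

Let $N:=2k/\psi$ and $\eta:=1/N$. Draw $z\in\{-1,1\}^k$ uniformly. Independently, draw $\tau\in\{0,\dots,N-1\}$ with $\Pr[\tau=t]$ proportional to $(1-\eta)^{N-1-t}$. Perform $\tau$ steps, each of which is one of the following.
\begin{itemize}
\item \emph{Move}, with probability $1/2$: pick a neighbor $y$ of the current vertex $x$ with probability $w_{xy}/d_x$, and go there with probability $\frac\psi k(f^z_{xy})^+$.
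\item \emph{Refresh}, with probability $\psi/2$: pick $i\in\{1,\dots,k\}$ uniformly, and replace $z_i$ by a random sign with mean $\beta^i_x$.
\item Otherwise, do nothing.
\end{itemize}
\textbf{Output:} the current vertex.
\end{tcolorbox}

The imbalance caused by the moves is canceled exactly by the refreshes. So if the start is drawn in proportion to degree, $z$ stays uniform forever. On the other hand, $z_i$ records the side of the $i$-th bisection on which it was last refreshed. If the walker stayed on its original side of most bisections, the final $z$ would reveal $\Omega(k)$ bits about the start. But the start is described by $O(\log n)$ bits. For $k$ a large multiple of $\log n$, the walker must therefore cross many bisections.

\paragraph{Distributed Implementation.}
A walker is a token of $O(\log n)$ bits, and Item 2 of \Cref{thm:walk} bounds the number of tokens on an edge. By replaying the tokens, we can multiply a vector by the Laplacian of the routed pairs. The flows come from an iteration that takes one round and contracts at rate $1-\Theta(\psi/\log n)$. Since it is a contraction, rounding errors are not amplified.

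\subsection{Outline}
\Cref{sec:flows} proves \Cref{thm:flow,thm:walk}. \Cref{sec:cut} describes the outer loop and proves \Cref{thm:weighted} as a warm-up, followed by \Cref{thm:main} and \Cref{thm:spectral}. \Cref{app:mmw} proves the two standard facts about matrix exponentials that we use.

\section{Computing and Superposing Flows}\label{sec:flows}
\subsection{Notation}
On $\R^V$ we use the inner product $\langle a,a'\rangle:=\sum_xd_xa_xa'_x$ and its norm $\|\cdot\|$. We write
\[
\Var(a):=\min_{m\in\R}\|a-m\one\|^2=\frac1{2U}\sum_{x,y}d_xd_y(a_x-a_y)^2 .
\]
For a flow $f$, the net amount leaving $S$ is $\sum_{x\in S}d_x(\dv f)_x$. In particular, $\langle\dv f,\one\rangle=0$.

The letter $c$ denotes a sufficiently large constant that controls failure probabilities and precision. We assume that $n$ exceeds a suitable constant, since otherwise one vertex can collect the graph. We have $\phi\ge1/U$, and ball growing gives $D=O(\log n/\phi)$; see~\cite{MdV25}. All algorithms first spend $O(D)$ rounds to build a BFS tree and to announce its depth, $n$, $U$, and $W$. On this tree, $t$ global sums take $O(D+t)$ rounds.

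\subsection{A Single Flow}
\ThmFlow*
\begin{proof}
Let $h:=\lceil\log_{1+\psi}U\rceil=O(\log n/\psi)$, $\alpha:=1/(96h)$, and $\gamma:=1-\alpha$. Then $\alpha\le\psi$ and $\gamma\ge1/2$. Let $\clip(t)$ be the point of $[-1/\psi,1/\psi]$ closest to $t$.

Consider vectors $a$ with one entry $a_{xy}$, held by $x$, for each ordered pair of neighbors. They need not be antisymmetric. Define $\dv a$ by the same formula as for flows, and let $\|a\|_w^2:=\sum_{(x,y)}w_{xy}a_{xy}^2$. Starting from $a=0$, we iterate the map $\mathcal M$ given by
\begin{align*}
p_x&:=(\dv a)_x+\tfrac{2\gamma}{1+\gamma}b_x, & o_{xy}&:=2p_x-a_{xy},\\
f_{xy}&:=\clip\bigl((o_{xy}-o_{yx})/2\bigr), & \mathcal M(a)_{xy}&:=\gamma(o_{xy}-2f_{xy}).
\end{align*}
The only communication is that $x$ sends $o_{xy}$ to $y$.

\textbf{Contraction.}
On the entries held by one vertex, $a\mapsto o$ is the reflection in the line of constant vectors, followed by a translation. So it is an isometry for $\|\cdot\|_w$. On the two entries of one edge, $o\mapsto o-2f$ preserves the sum and maps the half-difference $t$ to $t-2\clip(t)$. This function is $1$-Lipschitz. Hence $\mathcal M$ is a $\gamma$-contraction. It has a unique fixed point $a^*$, and $\|a^*\|_w\le\|\mathcal M(0)\|_w/\alpha\le2\sqrt U/\alpha$.

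\textbf{The fixed point.}
From now on, $p,o,f$ denote the values at $a^*$. Eliminating $a^*$ from $a^*=\gamma(o-2f)$ and $o_{xy}=2p_x-a^*_{xy}$ gives
\begin{equation}\label{eq:fix}
(1+\gamma)o_{xy}=2p_x+2\gamma f_{xy}.
\end{equation}
We also have $\dv o=2p-\dv a^*=p+\frac{2\gamma}{1+\gamma}b$. Applying $\dv$ to \eqref{eq:fix} therefore yields
\begin{equation}\label{eq:res}
\dv f=b-r,\qquad\text{where } r:=\frac\alpha{2\gamma}\,p .
\end{equation}
In particular, $\langle p,\one\rangle=0$. Substituting \eqref{eq:fix} into the definition of $f$ gives $f_{xy}=\clip\bigl(f_{xy}+\frac{p_x-p_y-\alpha f_{xy}}{1+\gamma}\bigr)$. So $p_x-p_y-\alpha f_{xy}$ can be positive only if $f_{xy}=1/\psi$, and negative only if $f_{xy}=-1/\psi$. This means that
\begin{equation}\label{eq:sat}
f_{xy}=\clip\bigl((p_x-p_y)/\alpha\bigr).
\end{equation}
At a vertex that maximizes $p$, and hence $r$, \eqref{eq:sat} gives $\dv f\ge0$, and \eqref{eq:res} then gives $r\le1$. The minimum is symmetric. Thus $|r_x|\le1$, $|p_x|\le2/\alpha$, and $|(\dv f)_x|\le2$ for all $x$. It follows that the net flow out of any set $S$ is at most $2\nu(S)$.

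\textbf{Bit precision.}
We round each $o_{xy}$ to a multiple of $n^{-c}$, and both endpoints use the rounded value. This changes $\mathcal M(a)$ by at most $\sqrt Un^{-c}$ in norm. After $t$ iterations, the distance to $a^*$ is at most $(2\gamma^t+n^{-c})\sqrt U/\alpha$. So messages have $O(\log n)$ bits. After $O(\log n/\alpha)=O(\log^2n/\psi)$ iterations, the computed values $\tilde p,\tilde f$ are within $1/16$ of $p,f$ in every entry. Moreover, $\tilde f$ is a flow with $|\tilde f_{xy}|\le1/\psi$.

\textbf{Level cuts.}
Let $q_x$ be the integer nearest to $\tilde p_x$, so $|q_x-p_x|\le1$. Let $S_j:=\{x:q_x\ge j\}$. Only indices with $|j|=O(1/\alpha)$ give proper nonempty sets, and we compute the conductances of all these sets in $O(D+1/\alpha)$ rounds. If one is at most $4\psi$, we return that set. Suppose that none is.

Call an edge $xy$ with $x\in S_j$ and $y\notin S_j$ \emph{long} if $q_x-q_y\ge3$, and \emph{short} otherwise. A long edge has $p_x-p_y\ge1\ge\alpha/\psi$, so $f_{xy}=1/\psi$ by \eqref{eq:sat}. A short edge has $f_{xy}\ge-1/\psi$. The total weights of the two kinds of edges therefore satisfy
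\[
w_{\rm long}-w_{\rm short}\le2\psi\,\nu(S_j)\qquad\text{and}\qquad w_{\rm long}+w_{\rm short}>4\psi\,\nu(S_j).
\]
Hence $w_{\rm short}>\psi\,\nu(S_j)$. Short edges end in $S_{j-2}\setminus S_j$. So $\Vol(S_{j-2})\ge(1+\psi)\Vol(S_j)$ whenever $0<\Vol(S_j)\le U/2$.

By the choice of $h$, the set $\{x:q_x\ge\max q-2h\}$ has volume more than $U/2$. The same argument for the complements shows this for $\{x:q_x\le\min q+2h\}$. These two sets intersect, so $\max q-\min q\le4h$. Since $\langle p,\one\rangle=0$, we get $|p_x|\le4h+2\le6h$, and so $|r_x|\le6h\alpha=1/16$.

By \eqref{eq:res}, $\dv\tilde f$ is within $1/8$ of $b$ at every vertex. We return $\frac89\tilde f$. Its divergence is at most $1$ in absolute value, and is within $2/9<1/4$ of $b$.
\end{proof}

\subsection{Many Flows at Once}
\ThmWalk*
\begin{proof}
The steps are well defined because $|f^z_{xy}|\le k/\psi$ and $|\beta^i_x|\le1$. Let $(X_t,Z_t)_{0\le t\le N}$ be the vertex and the signs when we run all $N$ steps. The output is $X_\tau$, and $\tau$ is independent of this chain. We write $\E_x$ for expectation given $X_0=x$.

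\textbf{Stationarity.}
Put mass $d_x$ on every state $(x,z)$ and perform one step. Moves carry mass $\eta w_{xy}(f^z_{xy})^+$ from $(x,z)$ to $(y,z)$. By antisymmetry, the net mass that leaves $(x,z)$ through moves is
\[
\eta\sum_yw_{xy}\bigl((f^z_{xy})^+-(f^z_{yx})^+\bigr)=\eta\sum_yw_{xy}f^z_{xy}=\eta d_x\sum_iz_i\beta^i_x .
\]
Let $z'$ be $z$ with its $i$-th sign flipped. Refreshes carry mass $\eta d_x(1-z_i\beta^i_x)/2$ from $(x,z)$ to $(x,z')$, and mass $\eta d_x(1+z_i\beta^i_x)/2$ back. So the net mass that leaves $(x,z)$ through refreshes is $-\eta d_x\sum_iz_i\beta^i_x$. The two terms cancel. Hence the distribution $\pi(x,z):=2^{-k}d_x/U$ is stationary, which gives Item 1.

\textbf{Congestion.}
Start $d_x$ walks at each $x$, and let them run for all $N$ steps; this only adds crossings. At every time, the expected number of walks in state $(x,z)$ is $2^{-k}d_x$. With $z$ uniform, the expected number that cross $e=xy$ in one step, in either direction, is
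\[
\eta w_e\,\E_z|f^z_{xy}|\le\eta w_e\Bigl(\sum_i(f^i_{xy})^2\Bigr)^{1/2}\le\frac{\eta w_e\sqrt k}\psi=\frac{w_e}{2\sqrt k}.
\]
This gives Item 2.

\textbf{Mixing.}
In each step, sign $i$ is refreshed with probability $\eta$. Hence
\[
\E_x[Z_{t+1,i}]=(1-\eta)\,\E_x[Z_{t,i}]+\eta\,\E_x[\beta^i_{X_t}].
\]
Let $v:=\E_x[Z_N]\in\R^k$ and $\zeta:=1-(1-\eta)^N\ge1-1/e$. Since $\E_x[Z_0]=0$, the choice of $\tau$ gives
\begin{equation}\label{eq:memory}
v_i=\sum_{t=0}^{N-1}\eta(1-\eta)^{N-1-t}\,\E_x[\beta^i_{X_t}]=\zeta\,(P\beta^i)_x .
\end{equation}
If the chain starts from $\pi$, then $Z_N$ is uniform and the event $X_0=x$ has probability $d_x/U$. Write $|v|^2=\sum_iv_i^2$. By Jensen's inequality and $\cosh t\le e^{t^2/2}$,
\[
e^{|v|^2}\le\E_x\bigl[e^{v\cdot Z_N}\bigr]\le\frac U{d_x}\,\E_\pi\bigl[e^{v\cdot Z_N}\bigr]=\frac U{d_x}\prod_i\cosh v_i\le\frac U{d_x}\,e^{|v|^2/2}.
\]
So $|v|^2\le2\ln(U/d_x)$. Item 3 follows from \eqref{eq:memory} and $2/\zeta^2\le6$.
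\end{proof}

\section{Approximating the Sparsest Cut}\label{sec:cut}
\subsection{The Matrix Exponential Method}\label{ssec:framework}
This subsection puts the method of~\cite{AK16,OSVV08} in the form we need. Its two lemmas are standard, and are proved in \Cref{app:mmw}.

\paragraph{Demands.}
A \emph{demand} is a nonnegative matrix $H\in\R^{V\times V}$ with $\sum_y(H_{xy}+H_{yx})\le3d_x$ for every $x$. Let $H(\partial S)$ be the sum of $H_{xy}$ over the ordered pairs separated by $S$. The Laplacian of $H$ is the self-adjoint operator
\[
(L_Ha)_x:=\frac1{6d_x}\sum_y(H_{xy}+H_{yx})(a_x-a_y),\qquad\text{with}\quad\langle a,L_Ha\rangle=\frac16\sum_{x,y}H_{xy}(a_x-a_y)^2 .
\]
Since $(a_x-a_y)^2\le2a_x^2+2a_y^2$, we have $0\preceq L_H\preceq I$.

\paragraph{Probes.}
Let $A$ be a sum of such Laplacians. An \emph{ideal probe} of $A$ is the vector $\hat g:=e^{-A/2}u$, where the entries $u_x\sim\mathcal N(0,1/d_x)$ are independent. Each difference $\hat g_x-\hat g_y$ is a centered Gaussian. We denote its standard deviation by $\sigma_{xy}$, and define the potential
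\[
\Phi(A):=\E[\Var(\hat g)]=\frac1{2U}\sum_{x,y}d_xd_y\sigma_{xy}^2 .
\]
We will use that $\Pr[|\hat g_x-\hat g_y|\ge0.6\,\sigma_{xy}]>0.54$. The algorithm works with a finite-precision version of $\hat g$, which we call a \emph{probe}.

\begin{restatable}[Bit Precision]{lemma}{LemProbe}\label{lm:probe}
Let $R\ge\ln U$, and let $A$ be a sum of at most $R$ Laplacians of demands. Using $O(R)$ multiplications by $A$, the vertices can sample a vector $g$, coupled with an ideal probe $\hat g$, such that with probability at least $1-e^{-n}$,
\[
|(g_x-g_y)-(\hat g_x-\hat g_y)|\le\sigma_{xy}/10\qquad\text{for all }x,y.
\]
All numbers have $O(R)$ bits, and the multiplications need only additive accuracy $2^{-\Theta(R)}$.
\end{restatable}
We call $g$ \emph{accurate} if these inequalities hold.

\paragraph{Bisections.}
Given a probe $g$, order the vertices by $g_x$, breaking ties by identifier. The \emph{pivot} $x^*$ is the first vertex at which the cumulative volume reaches $U/2$, and $m:=g_{x^*}$ is the \emph{median}. The \emph{bisection} of $g$ is the vector $b$ that equals $-1$ before $x^*$ and $1$ after it, with $b_{x^*}\in[-1,1]$ chosen so that $\langle b,\one\rangle=0$. Finding the pivot's key bit by bit takes $O(RD)$ rounds.

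\begin{tcolorbox}[title=\textbf{Test$(\psi)$ with parameters $k$ and $R$},colback=gray!8,colframe=gray!40,coltitle=black]
Set $A:=0$. In each phase $j=1,\dots,R$:
\begin{enumerate}
\item Draw $k$ independent probes $g^1,\dots,g^k$ of $A$, and compute their bisections $b^1,\dots,b^k$.
\item Apply \Cref{thm:flow} to each $b^i$. If it finds a cut, return that cut.
\item Otherwise, build a demand $H_j$ from the $k$ flows, and set $A:=A+L_{H_j}$.
\end{enumerate}
\end{tcolorbox}

Our two algorithms differ in $k$, $R$, and Step 3. The \emph{gain} of phase $j$ is $\Gamma:=\Phi(A)$ if the phase returns a cut, and $\Gamma:=\frac1{12}\sum_{x,y}(H_j)_{xy}\sigma_{xy}^2$ otherwise. Here $A$ and $\sigma$ refer to the start of the phase.

\begin{restatable}{lemma}{LemMMW}\label{lm:mmw}
Let $0<\kappa\le1$ and $R:=\lceil2(c+1)\ln U/\kappa\rceil$. Suppose that every phase, conditioned on the earlier ones, satisfies $\E[\Gamma]\ge\kappa\,\Phi(A)$. Then with probability at least $1-n^{-c}$, either the test returns a cut or $\sum_{j=1}^RH_j(\partial S)\ge\kappa R\,\nu(S)$ for all $S$.
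\end{restatable}

\paragraph{Searching for $\psi$.}
We run the test for $\psi=1,\frac12,\frac14,\dots$ until it fails to return a cut. We output the last cut returned, or a single vertex if there was none.

\begin{lemma}\label{lm:search}
Suppose that Test$(\psi)$ takes $O(t/\psi+t'D)$ rounds, and w.h.p.\ returns a cut whenever $\psi>\Lambda\phi$. Then the search takes $O((t+t'\log^2n)/\phi)$ rounds, and w.h.p.\ finds a cut of conductance at most $8\Lambda\phi$.
\end{lemma}
\begin{proof}
A value $\psi$ is tested only when we already hold a cut of conductance at most $8\psi$. So all tested values are at least $\phi/8\ge1/(8U)$, and there are $O(\log n)$ of them. The round bound follows from a geometric sum and $D=O(\log n/\phi)$. W.h.p.\ the last tested value is at most $\Lambda\phi$.
\end{proof}

\subsection{Warm-up: One Flow per Phase}
For \Cref{thm:weighted} we take $k=1$. To keep the bandwidth independent of the weights, we turn the flow into a demand without following individual paths.

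\begin{lemma}\label{lm:oneflow}
Let $f$ be a $\psi$-flow that fits the bisection of a probe $g$. There is a demand $H$ with
\[
H(\partial S)\le w(\partial S)/\psi\ \text{ for all }S,\qquad\text{and}\qquad\sum_{x,y}H_{xy}(g_x-g_y)^2\ge\tfrac12\Var(g).
\]
Given $f$, a multiplication by $L_H$ as needed in \Cref{lm:probe} takes $O(R/\psi)$ rounds.
\end{lemma}
\begin{proof}
Let $\beta:=\dv f$, $F_{xy}:=w_{xy}f_{xy}^+$, $s_x:=d_x\beta_x^+$, and $t_x:=d_x(-\beta_x)^+$. The throughput of $x$ is
\[
\omega_x:=s_x+\sum_yF_{yx}=t_x+\sum_yF_{xy}\le2d_x/\psi .
\]
We ignore vertices with $\omega_x=0$. Inject mass $s_x$ at each $x$. Of the mass present at $x$, a fraction $t_x/\omega_x$ stops and a fraction $Q_{xy}:=F_{xy}/\omega_x$ continues to $y$. The mass that follows the walk $x_0,\dots,x_j$ and then stops is
\begin{equation}\label{eq:walkweight}
s_{x_0}\,t_{x_j}\prod_{i<j}F_{x_ix_{i+1}}\Big/\prod_{i\le j}\omega_{x_i}.
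\end{equation}
As row vectors, $\omega=s+\omega Q$, and so $\sum_{j\ge0}sQ^j\le\omega$. Hence all mass eventually stops, and at most $F_{xy}$ mass crosses from $x$ to $y$. In particular, the walks starting at $x$ have total mass $s_x$. Reversing $f$ and the walk leaves \eqref{eq:walkweight} unchanged, so the walks ending at $x$ have total mass $t_x$.

\textbf{Long walks.}
Every $x\ne x^*$ has $|\beta_x|\ge3/4$. So it is a \emph{source}, with $s_x/\omega_x\ge3\psi/8$, or a \emph{sink}, with $t_x/\omega_x\ge3\psi/8$. A walk with at least $4\ell$ edges makes at least $2\ell$ visits to vertices other than $x^*$. It thus makes $\ell$ visits to sinks or $\ell$ visits to sources. Walks of the first kind have total mass at most $U(1-3\psi/8)^{\ell-1}$. By reversal, so do walks of the second kind. Choose $\ell=O(\log n/\psi)$ so that the two bounds sum to at most $1/4$.

\textbf{The demand.}
Let $H_{xy}:=s_x\sum_{j<4\ell}(Q^j)_{xy}\,t_y/\omega_y$ be the mass of the remaining walks from $x$ to $y$. The sum $\sum_y(H_{xy}+H_{yx})$ is at most $d_x$. For $x\ne x^*$, it is at least $3d_x/4-1/4\ge d_x/2$. A walk with endpoints separated by $S$ crosses $\partial S$, so $H(\partial S)\le w(\partial S)/\psi$. If $H_{xy}>0$, then $\beta_x>0>\beta_y$, and hence $g_x\ge m\ge g_y$. Since $g_{x^*}=m$,
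\[
\sum_{x,y}H_{xy}(g_x-g_y)^2\ge\sum_{x,y}H_{xy}\bigl((g_x-m)^2+(g_y-m)^2\bigr)\ge\tfrac12\|g-m\one\|^2\ge\tfrac12\Var(g).
\]

\textbf{Bit precision.}
We obtain $L_Ha$ from $Ha$, $H^Ta$, $H\one$, and $H^T\one$. These take $O(\ell)$ multiplications by $Q$ or $Q^T$, each of which exchanges one number per edge. The matrix $Q$ does not increase $\ell_\infty$-norms, and $Q^T$ does not increase $\ell_1$-norms. So the total error is at most $n^{O(1)}$ times the rounding unit, and $O(R)$ bits per number suffice. This gives $O(\ell R/\log n)=O(R/\psi)$ rounds.
\end{proof}

\ThmWeighted*
\begin{proof}
Run the test with $k=1$, using \Cref{lm:oneflow} in Step 3. Consider one phase. Let $\mathcal E$ be the event that $g$ is accurate and $|\hat g_x-\hat g_y|\le3\sqrt{\ln n}\,\sigma_{xy}$ for all $x,y$. By the Gaussian tail bound, $\Pr[\mathcal E]\ge0.96$.

On $\mathcal E$ we have $(g_x-g_y)^2\le16\ln n\cdot\sigma_{xy}^2$ for all $x,y$. This implies $\Gamma\ge\Var(g)/(384\ln n)$: by the definition of $\Phi$ if a cut is returned, and by \Cref{lm:oneflow} otherwise. For each pair $x,y$, with probability at least $1/2$ both $\mathcal E$ and $|g_x-g_y|\ge\sigma_{xy}/2$ hold. So $\E[\one_{\mathcal E}\Var(g)]\ge\Phi(A)/8$.

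\Cref{lm:mmw} therefore applies with $\kappa=1/(3072\ln n)$ and $R=O(\log^2n)$. Let $S^*$ be a sparsest cut. W.h.p., the test returns a cut or $\kappa R\,\nu(S^*)\le R\,w(\partial S^*)/\psi$. The latter is impossible when $\psi>\phi/\kappa$.

\textbf{Round complexity.}
A multiplication by $A$ takes $O(R^2/\psi)$ rounds, so a probe takes $O(R^3/\psi)$. Including bisections and flows, the test takes $O(R^4/\psi+R^2D)$ rounds. \Cref{lm:search} completes the proof.
\end{proof}

\subsection{\texorpdfstring{\CONGEST Upper Bound with Ratio $O(\sqrt{\log n})$}{CONGEST Upper Bound with Ratio O(sqrt(log n))}}
We now take $k:=\lceil C\ln U\rceil$ for a sufficiently large constant $C\ge768$. Call the probes $g^1,\dots,g^k$ of a phase \emph{typical} if, for all $x\ne y$,
\begin{enumerate}
\item[(a)] $\sum_i(g^i_x-g^i_y)^2\le2k\sigma_{xy}^2$, and
\item[(b)] more than $k/2$ indices $i$ satisfy $|g^i_x-g^i_y|\ge\sigma_{xy}/2$.
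\end{enumerate}
The probes are typical with probability at least $1/2$. Indeed, fix a pair $x\neq y$. By Chernoff bounds, with probability $1-e^{-\Omega(k)}$ the ideal probes satisfy (a) with $1.5$ in place of $2$, and (b) with $0.6\,\sigma_{xy}$ in place of $\sigma_{xy}/2$. If all probes are accurate, this implies (a) and (b), since $(\sqrt{1.5}+0.1)^2<2$. A union bound over the pairs and the probes proves the claim.

The next lemma says that the sign walk travels a constant fraction of the average distance. It holds for every choice of flows, so it does not matter that the flows depend on the probes.

\begin{lemma}\label{lm:far}
Let $g^1,\dots,g^k$ be typical, and let $f^i$ be a $\psi$-flow that fits the bisection $b^i$ of $g^i$. The matrix $P$ of \Cref{thm:walk} satisfies
\[
\sum_{x,y}d_xP_{xy}\sigma_{xy}^2\ge\Phi(A)/512 .
\]
\end{lemma}
\begin{proof}
Let $\rho_x:=(\sum_yP_{xy}\sigma_{xy}^2)^{1/2}$, and let $m_i$ be the median of $g^i$. Call an index $i$ \emph{good for $x$} if
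\[
|(P\beta^i)_x|\le\tfrac14\qquad\text{and}\qquad\sum_yP_{xy}(g^i_x-g^i_y)^2\le16\rho_x^2 .
\]
By Item 3 of \Cref{thm:walk}, at most $96\ln U\le k/8$ indices violate the first condition. By (a), the left-hand sides of the second condition sum to at most $2k\rho_x^2$, so at most $k/8$ indices violate it. Thus at least $3k/4$ indices are good for $x$.

We claim that $|g^i_x-m_i|\le8\rho_x$ if $i$ is good for $x$. By symmetry, assume $g^i_x>m_i$. Since $f^i$ fits $b^i$, we have $(Pb^i)_x\le1/2$. Now $b^i_y=1$ whenever $g^i_y>m_i$, and $b^i_y\ge-1$ always. So with probability at least $1/4$, the walk from $x$ ends at a vertex $y$ with $g^i_y\le m_i$. The second condition then gives $\frac14(g^i_x-m_i)^2\le16\rho_x^2$, as claimed.

Let $x\ne y$. At least $k/2$ indices are good for both vertices. By (b), one of them satisfies
\[
\sigma_{xy}/2\le|g^i_x-g^i_y|\le|g^i_x-m_i|+|g^i_y-m_i|\le8(\rho_x+\rho_y).
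\]
Hence $\sigma_{xy}^2\le512(\rho_x^2+\rho_y^2)$. Multiplying by $d_xd_y/(2U)$ and summing over all pairs gives $\Phi(A)\le512\sum_xd_x\rho_x^2$.
\end{proof}

\ThmMain*
\begin{proof}
We implement Step 3 as follows. Every vertex $x$ launches $d_x$ tokens, which perform independent sign walks for the $k$ flows of the phase. If more than $2d_y$ tokens end at a vertex $y$, all of them are discarded. Let $H_{xy}$ be the number of remaining tokens that went from $x$ to $y$. The row sums of $H$ are at most $d_x$ and its column sums are at most $2d_y$, so $H$ is a demand. We first analyze the test without regard to bandwidth.

\textbf{Gain.}
Condition on the flows, and on a given token ending at $y$. By Item 1 of \Cref{thm:walk}, the expected number of other tokens that end at $y$ is at most $d_y$. With probability at least $1/2$ there are fewer than $2d_y$ of them, in which case the token is kept. So $\E[H_{xy}]\ge d_xP_{xy}/2$.

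Given typical probes, either a cut is returned and $\Gamma=\Phi(A)$, or \Cref{lm:far} gives $\E[\Gamma]\ge\Phi(A)/(12\cdot2\cdot512)$. The probes are typical with probability at least $1/2$. So \Cref{lm:mmw} applies with the constant $\kappa=2^{-15}$ and $R=O(\log n)$.

\textbf{Concentration.}
Let $\mu\ge1$. Suppose that $Y_j$, conditioned on everything before the tokens of phase $j$ are launched, is a sum of independent indicators with mean at most $\mu$. Set $Y_j:=0$ if they are never launched. The conditional expectation of $e^{Y_j}$ is then at most $e^{(e-1)\mu}\le e^{2\mu}$. By Markov's inequality,
\begin{equation}\label{eq:chernoff}
\Pr\Bigl[\sum_{j=1}^RY_j>3R\mu\Bigr]\le e^{-R\mu}\le n^{-c}.
\end{equation}

\textbf{Approximation ratio.}
Fix a sparsest cut $S^*$. Let $Y_j\ge H_j(\partial S^*)$ count the tokens of phase $j$ whose endpoints are separated by $S^*$. Each of them crosses $\partial S^*$. By Item 2 of \Cref{thm:walk}, \eqref{eq:chernoff} applies with $\mu=\sqrt k\,w(\partial S^*)/\psi$. Together with \Cref{lm:mmw}, w.h.p.\ the test returns a cut or
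\[
\kappa R\,\nu(S^*)\le\sum_jH_j(\partial S^*)\le3R\sqrt k\,w(\partial S^*)/\psi .
\]
The latter is impossible when $\psi>\Lambda\phi$ for $\Lambda:=3\sqrt k/\kappa=O(\sqrt{\log n})$.

\textbf{Bandwidth.}
A token consists of a name, its $k$ signs, and its stopping time, which is $O(\log n)$ bits. The vertex that holds it knows the incident flow values and can perform a step locally.

Fix an edge $e$ and a step $t\le N$. Let $Y_j$ count the tokens of phase $j$ that cross $e$ in their $t$-th step. By Item 2 of \Cref{thm:walk}, \eqref{eq:chernoff} applies with $\mu=W$. There are $n^{O(1)}$ pairs $(e,t)$. So w.h.p., for every such pair, at most $3RW$ tokens \emph{from all phases together} cross $e$ in their $t$-th step. We reserve $O(RW)$ rounds for each step. If that is ever too few, the test is aborted at the end of the phase without a cut, which adds only a polynomially small failure probability.

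Each vertex records the tokens that pass through it. To compute $Aa$, we replay the walks of all earlier phases simultaneously, step by step. A token that went from $x$ to $y$ carries $a_x$ to $y$. We then replay the walks backwards, and the token brings $x$ either $a_y$ or the notice that it was discarded. Each vertex can now evaluate its entry of $Aa$. The numbers have $O(R)=O(\log n)$ bits. So one multiplication by $A$, like one launch of tokens, takes $O(NRW)=O(W\log^2n/\psi)$ rounds.

\textbf{Round complexity.}
In one phase, the probes need $O(kR)$ multiplications, which take $O(W\log^4n/\psi)$ rounds. The bisections take $O(kRD)$ rounds, and the flows take $O(kD+k\log^2n/\psi)$. Over $R$ phases, the test takes $O(W\log^5n/\psi+D\log^3n)$ rounds. \Cref{lm:search} completes the proof.
\end{proof}

\subsection{The Spectral Estimate in Optimal Time}
The algorithm of~\cite{MdV25} repeats the power method $O(\log n)$ times to boost its success probability. We avoid the repetitions by drawing the start vector from a larger range, and we shorten the single run with Chebyshev polynomials.

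\ThmSpectral*
\begin{proof}
Let $(La)_x:=\frac1{d_x}\sum_yw_{xy}(a_x-a_y)$. This operator is self-adjoint, satisfies $L\one=0$, and has the eigenvalues of the normalized Laplacian, which lie in $[0,2]$. Define $\delta\in(0,1)$ by $(1-\delta)^{-2}=1+\eps$. For $n^{-O(1)}\le\theta\le2$, we describe a \emph{trial} that says no if $\lambda_2\ge\theta$, and w.h.p.\ says yes if $\lambda_2\le(1-\delta)\theta$.

The Chebyshev polynomials satisfy $T_{\ell+1}(t)=2tT_\ell(t)-T_{\ell-1}(t)$. They are bounded by $1$ in absolute value on $[-1,1]$, and for $s\ge0$,
\[
\tfrac12(1+\sqrt{2s})^\ell\le T_\ell(1+s)\le e^{\ell\sqrt{2s}}.
\]
Let $M:=I+(\theta I-L)/2$. Each vertex draws $u_x$ uniformly from $\{1,\dots,n^c\}$, so $\|u\|\le B:=n^c\sqrt U$. Using the recurrence, we compute $a:=T_\ell(M)u$ with $\ell$ exchanges between neighbors. The trial says yes if $\Var(a)>2B^2$.

If $\lambda_2\ge\theta$, the eigenvalues of $M$ on $\one^\perp$ lie in $[0,1]$, and so $\Var(a)\le B^2$.

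\textbf{Success probability.}
Let $\lambda_2\le(1-\delta)\theta$, and let $v$ be a unit eigenvector for $\lambda_2$. Some vertex $x$ has $d_x|v_x|\ge\sqrt{d_x}\,|v_x|\ge1/\sqrt n$. Given the other entries of $u$, at most one value of $u_x$ makes $|\langle u,v\rangle|<1/(2\sqrt n)$. So with probability at least $1-n^{-c}$,
\[
\sqrt{\Var(a)}\ge|\langle a,v\rangle|\ge\frac{(1+\sqrt{\delta\theta})^\ell}{4\sqrt n}\ge2B
\]
for a suitable $\ell=O(\log n/\sqrt\theta)$.

\textbf{Bit precision.}
The spectrum of $M$ lies in $[0,1+\theta/2]$, so all iterates have norm at most $e^{\ell\sqrt\theta}B=n^{O(1)}$. An error made $j$ steps before the end is multiplied by the $j$-th Chebyshev polynomial of the second kind, evaluated at $M$. This operator has norm at most $(j+1)e^{j\sqrt\theta}=n^{O(1)}$. Hence $O(\log n)$ bits per number determine $\Var(a)$ up to an error below $1$, which does not change the answer in either case.

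\textbf{Round complexity.}
We run the trials for $\theta_j:=2(1-\delta)^j$, $j=1,2,\dots$, one after another, without waiting for their answers. In alternate rounds, we pipeline the sums $\langle a,\one\rangle$ and $\|a\|^2$ to the root, which learns each answer with a delay of $O(D)$. If trial $j$ is the first to say no, the root stops the computation and announces $\tilde\lambda:=\theta_{j-1}$.

We have $\lambda_2\le\theta_{j-1}$, because trial $j-1$ said yes or $j=1$. W.h.p.\ we also have $\lambda_2>(1-\delta)\theta_j=\tilde\lambda/(1+\eps)$. The lengths of the trials grow geometrically, and $\theta_j\ge(1-\delta)\lambda_2\ge n^{-O(1)}$. So the algorithm takes $O(D+\log n/\sqrt{\lambda_2})$ rounds. The remaining claims follow from $\phi^2/2\le\lambda_2\le2\phi$ and $D=O(\log n/\phi)$.
\end{proof}

\begin{thebibliography}{CMGS25}\small
\bibitem[AK16]{AK16} S. Arora and S. Kale. A combinatorial, primal-dual approach to semidefinite programs. \emph{J. ACM} 63(2), 2016.
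\bibitem[ARV09]{ARV09} S. Arora, S. Rao, and U. Vazirani. Expander flows, geometric embeddings and graph partitioning. \emph{J. ACM} 56(2), 2009.
\bibitem[BFR19]{BFR19} J. Bierkens, P. Fearnhead, and G. Roberts. The zig-zag process and super-efficient sampling for Bayesian analysis of big data. \emph{Ann. Statist.} 47(3), 2019.
\bibitem[CLP99]{CLP99} F. Chen, L. Lov\'asz, and I. Pak. Lifting Markov chains to speed up mixing. \emph{STOC} 1999.
\bibitem[CMGS25]{CMGS25} D. Chen, S. Meierhans, M. Probst Gutenberg, and T. Saranurak. Parallel and distributed expander decomposition: simple, fast, and near-optimal. \emph{SODA} 2025. arXiv:2410.13451.
\bibitem[CS19]{CS19} Y.-J. Chang and T. Saranurak. Improved distributed expander decomposition and nearly optimal triangle enumeration. \emph{PODC} 2019.
\bibitem[DHN00]{DHN00} P. Diaconis, S. Holmes, and R. M. Neal. Analysis of a nonreversible Markov chain sampler. \emph{Ann. Appl. Probab.} 10(3), 2000.
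\bibitem[DMP15]{DMP15} A. Das Sarma, A. R. Molla, and G. Pandurangan. Distributed computation of sparse cuts via random walks. \emph{ICDCN} 2015.
\bibitem[HRW17]{HRW17} M. Henzinger, S. Rao, and D. Wang. Local flow partitioning for faster edge connectivity. \emph{SODA} 2017.
\bibitem[IMR14]{IMR14} R. Impagliazzo, C. Moore, and A. Russell. An entropic proof of Chang's inequality. \emph{SIAM J. Discrete Math.} 28(1), 2014.
\bibitem[KM15]{KM15} F. Kuhn and A. R. Molla. Distributed sparse cut approximation. \emph{OPODIS} 2015.
\bibitem[Kol25]{Kol25} V. Kolmogorov. A simpler and parallelizable $O(\sqrt{\log n})$-approximation algorithm for sparsest cut. \emph{ACM Trans. Algorithms} 21(4), 2025.
\bibitem[KRV09]{KRV09} R. Khandekar, S. Rao, and U. Vazirani. Graph partitioning using single commodity flows. \emph{J. ACM} 56(4), 2009.
\bibitem[KS26]{KS26} V. Kolmogorov and J. Spalding-Jamieson. Fast approximation algorithms for balanced edge and vertex separators. arXiv:2603.15782, 2026.
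\bibitem[KW92]{KW92} J. Kuczy\'nski and H. Wo\'zniakowski. Estimating the largest eigenvalue by the power and Lanczos algorithms with a random start. \emph{SIAM J. Matrix Anal. Appl.} 13(4), 1992.
\bibitem[LM79]{LM79} P.-L. Lions and B. Mercier. Splitting algorithms for the sum of two nonlinear operators. \emph{SIAM J. Numer. Anal.} 16(6), 1979.
\bibitem[LRS13]{LRS13} Y. T. Lee, S. Rao, and N. Srivastava. A new approach to computing maximum flows using electrical flows. \emph{STOC} 2013.
\bibitem[MdV25]{MdV25} Y. Maus \textcircled{r} T. de Vos. Distributed sparsest cut via eigenvalue estimation. arXiv:2508.19898, 2025.
\bibitem[OAI26]{OAI26} OpenAI. Near-square-root logarithmic integrality gaps for uniform sparsest cut. Preprint, \url{github.com/openai/math}, September 2026.
\bibitem[OSVV08]{OSVV08} L. Orecchia, L. J. Schulman, U. Vazirani, and N. K. Vishnoi. On partitioning graphs via single commodity flows. \emph{STOC} 2008.
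\bibitem[She09]{She09} J. Sherman. Breaking the multicommodity flow barrier for $O(\sqrt{\log n})$-approximations to sparsest cut. \emph{FOCS} 2009.
\bibitem[She17]{She17} J. Sherman. Area-convexity, $\ell_\infty$ regularization, and undirected multicommodity flow. \emph{STOC} 2017.
\bibitem[SJ89]{SJ89} A. Sinclair and M. Jerrum. Approximate counting, uniform generation and rapidly mixing Markov chains. \emph{Inf. Comput.} 82(1), 1989.
\bibitem[Spa26]{Spa26} J. Spalding-Jamieson. Optimal average distortion for non-expansive embeddings of Euclidean metrics into the line. arXiv:2610.41945, 2026.
\end{thebibliography}

\appendix
\section{The Matrix Exponential Method}\label{app:mmw}
For every $a\in\R^V$, the vector $u$ in the definition of an ideal probe satisfies $\E[\langle u,a\rangle^2]=\|a\|^2$. So $u$ is a standard Gaussian for our inner product.

\subsection{The Potential (Proof of Lemma~\ref{lm:mmw})}
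\LemMMW*
\begin{proof}
All Laplacians are self-adjoint and vanish on $\one$. We restrict them to $\one^\perp$ and take traces there. Since $u$ is a standard Gaussian,
\[
\Phi(A)=\Tr e^{-A}\qquad\text{and}\qquad\Tr(e^{-A}L_H)=\E\langle\hat g,L_H\hat g\rangle=\frac16\sum_{x,y}H_{xy}\sigma_{xy}^2 .
\]
The Golden--Thompson inequality states that $\Tr e^{X+Y}\le\Tr(e^Xe^Y)$ for self-adjoint $X,Y$. Since $0\preceq L_H\preceq I$, we also have $e^{-L_H}\preceq I-L_H/2$. So a phase that builds the demand $H$ satisfies
\[
\Phi(A+L_H)\le\Phi(A)-\tfrac12\Tr(e^{-A}L_H)=\Phi(A)-\Gamma .
\]
Let $\Phi_j$ be the potential after phase $j$, with $\Phi_j:=0$ once a cut has been returned. Then $\E[\Phi_j]\le(1-\kappa)\E[\Phi_{j-1}]$ and $\Phi_0=n-1$. By Markov's inequality,
\[
\Pr[\Phi_R>e^{-\kappa R/2}]\le ne^{-\kappa R/2}\le n^{-c}.
\]
Suppose that no cut is returned and $\Phi_R\le e^{-\kappa R/2}$. Then all eigenvalues of the final $A$ on $\one^\perp$ are at least $\kappa R/2$. For every $S$, we have $\Var(\one_S)=\Vol(S)\Vol(V\setminus S)/U\ge\nu(S)/2$. Therefore
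\[
\sum_jH_j(\partial S)=6\langle\one_S,A\one_S\rangle\ge3\kappa R\Var(\one_S)\ge\kappa R\,\nu(S).\qedhere
\]
\end{proof}

\subsection{Bit Precision (Proof of Lemma~\ref{lm:probe})}
\LemProbe*
\begin{proof}
We have $0\preceq A\preceq RI$. For $x\ne y$, let $a:=\one_{\{x\}}/d_x-\one_{\{y\}}/d_y$. Then $\hat g_x-\hat g_y=\langle\hat g,a\rangle$, and so
\[
\sigma_{xy}^2=\langle a,e^{-A}a\rangle\ge e^{-R}\|a\|^2\ge e^{-R}/U\ge e^{-2R}.
\]
All degrees are at least $1$, so it suffices to achieve $\|g-\hat g\|\le e^{-R}/20$.

Each vertex truncates $u_x$ to absolute value at most $2n/\sqrt{d_x}$. With probability at least $1-2ne^{-2n^2}\ge1-e^{-n}$, this changes no entry. After truncation, $\|u\|\le2n^{3/2}=2^{O(R)}$.

We sum the Taylor terms $y_0:=u$ and $y_j:=-Ay_{j-1}/(2j)$. They satisfy $\|y_j\|\le\|u\|(R/2)^j/j!$. This is always $2^{O(R)}$, and it is at most $2^{-j}\|u\|$ for $j\ge eR$. So $O(R)$ terms leave a remainder of norm at most $e^{-R}/40$. An error in one term changes the sum by at most $e^{R/2}$ times its norm. Hence it suffices to compute $u$ and each product to additive accuracy $2^{-\Theta(R)}$, using numbers with $O(R)$ bits.
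\end{proof}

\end{document}
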